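# Binary search trees under repeated deletions: a proof of the Culberson–Munro conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Update a binary search tree with $N$ keys repeatedly, each time deleting a random key by Hibbard's algorithm and inserting a fresh random key. The work of Culberson and Munro (1989) led to the conjecture, recorded by Knuth, that the steady-state average search time is asymptotic to $\sqrt{2N/(9\pi)}$. We prove this, with a polylogarithmic error term. We also find the depth of every key up to $o(\sqrt N)$, show that the height is asymptotic to $\sqrt{2N/\pi}$, and prove cutoff at $N^2$ updates. The leading-order depth and height results also hold for Knuth's variant of the algorithm.

## 1. Introduction

Consider a binary search tree holding $N$ distinct keys from the interval $(0,N)$. An *update* deletes a uniformly chosen key and then inserts an independent uniform key in a new leaf. We distinguish keys from the nodes that hold them. There are two standard rules for deleting the key held by a node $v$.

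* **Rule H** (Hibbard [9]; Algorithm D in [11, §6.2.2]). If $v$ has no right child, replace $v$ by its left subtree. Otherwise move the successor key into $v$, and replace the node that held the successor by its right subtree.
* **Rule K** (the variant in [11, §6.2.2]). If $v$ has no left child, replace $v$ by its right subtree. Otherwise use rule H.

Under either rule the chain has a unique stationary law, the *steady state* (see Section 7). Let $D$ be the average depth of the $N$ keys.

### Previous results

A tree built by random insertions has $\mathbb E D\sim2\ln N$, and Hibbard proved that one random deletion preserves the randomness of its shape. Knott found that this fails once insertions and deletions are mixed; see [13] for the history. Exact analyses exist for trees with at most three keys [10] and at most four keys [2]. Eppinger's simulations [6] showed that long sequences of updates make large trees worse than random.

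Culberson [3] and Culberson and Munro [5] proved that the average search cost is $\Theta(\sqrt N)$ in the simplified *exact fit domain* model, where each deleted key is reinserted with the same value. For fresh keys they gave a heuristic model and simulations [4]. Knuth [11, §6.2.2] records the resulting conjecture that the steady-state average search time is asymptotically $\sqrt{2N/(9\pi)}$. To my knowledge, not even a superlogarithmic lower bound has been proved for fresh keys.

### New results

We write $\tilde O(f)$ for $O(f\log^C N)$, with $C$ an absolute constant. Fix $\varepsilon\in(0,1)$. Theorems 1 and 2 hold uniformly over all initial trees and all numbers of updates $n\ge(1+\varepsilon)N^2$. In particular, they hold in the steady state.

**Theorem 1.** Under rule H,
$$\mathbb E D=\sqrt{\frac{2N}{9\pi}}+\tilde O(1).$$
Under rule K the same formula holds with error $\tilde O(N^{1/4})$.

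**Theorem 2.** Under either rule,
$$\frac1{\sqrt N}\max_{\text{keys }y}\Big|\operatorname{depth}(y)-\sqrt{2/\pi}\,\big(\sqrt N-\sqrt y\big)\Big|\longrightarrow0\quad\text{in probability.}$$
In particular, the height divided by $\sqrt{2N/\pi}$ tends to $1$ in probability.

**Theorem 3.** Under rule H, the worst-case total variation distance from the steady state tends to $1$ after $\lfloor(1-\varepsilon)N^2\rfloor$ updates, and to $0$ after $\lceil(1+\varepsilon)N^2\rceil$ updates.

### Method

The method resembles an idea of Frolkova and Mandjes [8]. They study an infinite-server queue in which a departing customer takes along everyone in front of him. They replace this discipline by its mirror image, which has the same law because service times are exponential. In the mirror image, influence runs in only one direction, so the queue can be solved level by level.

Here the keys are the customers, and a departing key hands its node to the next key above it. The mirror discipline runs backward in time and passes to the next key below. We solve it level by level in the key value. Each key then acts as a server that releases all lineages waiting at it in one batch. The time lag between two lineages is, up to a small error, an explicit one-dimensional martingale. No theorem of [8] is needed.

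The picture of nodes drifting and coalescing along the leftmost path is due to Culberson and Munro [3–5]. Duality for coalescing walks goes back to Arratia [1].

Throughout, $N$ is large, $w=\lceil\ln^2N\rceil$ and $W=w^9$. A quantity is *negligible* if it is $O(N^{-c})$ for every $c$.

## 2. The mirror system

**Time is measured backward:** time $t$ means $t$ units before we observe the tree.

Take $N$ independent *slots*. In each slot, a rate-one Poisson process cuts $\mathbb R$ into open intervals, and each interval receives an independent uniform value in $(0,N)$. These labelled intervals are the keys, and $\mathcal K$ is the set of all keys. We identify a key with its value $z$ and write $J(z)=(\alpha(z),\beta(z))$ for its *lifetime*. The key is inserted at time $\beta(z)$, is deleted at time $\alpha(z)$, and is *alive* at the times in $J(z)$.

Successive updates use independent uniform slots and values. So we can realize the chain by placing the initial keys in the slots and performing the last $n$ updates before the observation.

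For $J=(\alpha,\beta)$, define the nondecreasing map
$$f_J(t)=\begin{cases}\beta,&t\in J,\\ t,&t\notin J.\end{cases}$$

The *sweep* from level $x$ and time $t$ is defined as follows. Put $z_0=x$ and $t_0=t$. Let $z_{j+1}$ be the largest key below $z_j$ that is alive at $t_j$, and put $t_{j+1}=\beta(z_{j+1})$. Stop when there is no such key. This happens almost surely, since there are arbitrarily large times at which all $N$ keys exceed $z_1$.

Set $S_{x,t}(u)=t_j$ for $z_{j+1}\le u<z_j$, reading $z_{j+1}=0$ at the last step. Set $S_{x,t}(u)=t$ for $u\ge x$, and write $S_x=S_{x,0}$.

Equivalently, $S_{x,t}(u)$ is obtained from $t$ by applying $f_{J(z)}$ for the keys $z\in(u,x)$ in decreasing order. Hence it is nondecreasing in $x$ and $t$, and sweeps that merge stay together. For a key $z<x$, the values $S_{x,t}(z)$ and $S_{x,t}(z-)$ are the states just before and just after $z$ acts.

Put $t_*=(1+\varepsilon/2)N$.

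**Lemma 1.** There is an event $\mathcal G$, whose complement has negligible probability, on which the following hold.

* **(G1)** Every key whose lifetime meets $[0,3N]$ lives for time at most $w$. Fewer than $(1+\varepsilon)N^2$ updates occur in $[0,t_*+w]$.
* **(G2)** For each integer $j\in[0,3N]$, each interval of length $w$ in $(0,N)$ contains a key, not in slot 1, that is alive throughout $[j,j+1]$.
* **(G3)** At each time in $[0,3N]$, the number of alive keys in any interval $I\subset(0,N)$ differs from $|I|$ by at most $w(\sqrt{|I|}+1)$.
* **(G4)** For all integers $t\in[0,2N]$ and all $0\le u\le x\le N$,
$$|S_{x,t}(u)-t-(x-u)|\le w^4\sqrt{x-u+1}.$$

*Proof.* Properties (G1)–(G3) follow from exponential, Poisson and binomial tail bounds and a union bound. For (G3), use intervals with integer endpoints and the $O(N^2)$ configurations that occur.

For (G4), stationarity and monotonicity let us fix $t=0$ and an integer $x$. It suffices to prove the error bound $O(w\sqrt{x-u}+w^3)$.

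By memorylessness, the increments $t_{j+1}-t_j$ are independent standard exponentials. Let $R_j$ count the keys below $z_j$ that are alive at $t_j$. Given all lifetimes and all values at least $z_j$, the remaining values are independent and uniform on $(0,z_j)$. So the variables $e_j=R_j\ln(z_j/z_{j+1})$ also form a sequence of independent standard exponentials. Extend both sequences independently after the sweep stops. Outside a negligible event, for all $j\le2N$, the first $j$ terms of each sequence are at most $w$ and have sum within $w\sqrt j$ of $j$.

While $j<2N$ and $z_j\ge w^3$, (G3) gives
$$z_j-z_{j+1}=z_j(1-e^{-e_j/R_j})=e_j\big(1+O(w/\sqrt{z_j})\big).$$
Also $\sum_{i<j}(z_i-z_{i+1})/\sqrt{z_i}\le2\sqrt{x-z_j}$. Summing shows that both $j$ and $t_j$ equal
$$x-z_j+O\big(w\sqrt{x-z_j}+w^2\big).$$
In particular, the level falls below $w^3$ before step $2N$. This proves the bound for $u\ge w^3$.

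The law of the keys in a window of values is invariant under shifts of the window and of time. So, outside a negligible event, every sweep from level $w^3$ and an integer time in $[0,2N]$ advances by at most $2w^3$. By monotonicity this covers $u<w^3$. ∎

On $\mathcal G$, the tree at time $t_*$ holds exactly the keys of $\mathcal K$ alive at that time. We assume nothing about its shape.

For a key $z$ with $\beta(z)>0$, define its *heir* $\pi(z)$ recursively. If $z$ is alive at $0$, put $\pi(z)=z$. Otherwise let $z^+$ be the least key above $z$ that is alive at $\alpha(z)$, and put $\pi(z)=\pi(z^+)$. If there is no such key, put $\pi(z)=\infty$.

**Lemma 2 (duality).** For $x\in[0,N]$, we have $\pi(z)<x$ if and only if $S_x(z-)\ge\beta(z)$.

*Proof.* Both statements fail if $z\ge x$. Let $z<x$ and $a=\alpha(z)$. The second statement is equivalent to $S_x(z)>a$. If $a<0$, both statements hold.

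Let $a>0$. The map of a key that is not alive at $a$ preserves both $(-\infty,a]$ and $(a,\infty)$. So both statements fail if $z^+$ does not exist or $z^+\ge x$. Otherwise $S_x(z)>a$ if and only if $S_x(z^+-)>a$. The image of $f_{J(z^+)}$ avoids $J(z^+)$, which contains $a$. The last inequality is therefore equivalent to $S_x(z^+-)\ge\beta(z^+)$. Induct along the recursion defining $\pi$. ∎

Let $y$ be alive at $0$. Say that $y$ *reaches level* $u\in[0,y]$ if
$$S_{y,0}(u)<S_{y,\beta(y)}(u).$$
Below $y$, the second sweep equals $S_x$ for all $x$ slightly larger than $y$. Lemma 2 therefore gives
$$\pi(z)=y\quad\Longrightarrow\quad y\text{ reaches level }z,\ \text{ and }\ S_{y,\beta(y)}(z-)\ge\beta(z).\tag{1}$$

## 3. From sweeps to the tree

The *spine* is the path from the root to the minimum. The *age* of a node is the time at which it was created.

If a node has no right child, then its successor, when there is one, is held by an ancestor. The same is true of the predecessor when there is no left child. The deletion rules therefore give three facts.

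* **(T1)** Ancestors are older than descendants. A node that was created with key $z$ and still exists at time $0$ holds $\pi(z)$ and has age $\beta(z)$.
* **(T2)** A key can move only to an older node. After $z$ is deleted under rule H, its successor, if any, is in a node at least as old as the one that held $z$. Under rule K this is true of the successor or the predecessor, provided both exist.
* **(T3)** A spine key stays on the spine until it is deleted, and its successor, if any, is then on the spine. A key can join the spine in only two other ways: by being inserted as a new minimum, or, under rule K, from the right subtree of a deleted minimum.

A key at time $0$ is an *$s$-barrier* if it is on the spine or its node has age at least $s$. Put
$$h(s)=W\sqrt s\ \text{ under rule H},\qquad h(s)=W\min(s,\sqrt N)\ \text{ under rule K}.$$

**Lemma 3.** On $\mathcal G$, the following hold at time $0$.

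(a) Every key that reaches level $0$ is on the spine. Every spine key $y>W$ reaches level $W$.

(b) All nodes have age less than $t_*$. If the node holding $y$ has age at least $s\ge W$, then $y>s/2$ and $y$ reaches level $y-s/2$.

(c) Every interval of length $W\sqrt N$ in $(0,N)$ contains a spine key. For $1\le s\le4N$, every interval of length $h(s)$ in $(0,N)$ contains an $s$-barrier.

*Proof.* Put $t'=(1+\varepsilon/4)N$. By Lemma 2 and (G4),
$$\pi(z)<\infty\quad\Longrightarrow\quad\beta(z)\le S_N(0)<t'.\tag{2}$$
If $z$ is the last key used by $S_x$, then $z$ was inserted as a new minimum, and $\beta(z)=S_x(0)$. By Lemma 2 and (T3), $\pi(z)$ is a spine key below $x$. Applying Lemma 2 also at $x'<x$ gives
$$S_{x'}(0)<S_x(0)\quad\Longrightarrow\quad[x',x)\text{ contains a spine key}.\tag{3}$$

We also need a *speed bound*. Suppose we track a key and pass to a neighbouring key whenever the tracked key is deleted. We cannot jump over a key that stays alive. So, by (G2), the tracked value changes by at most $w$ during each interval $[j,j+1]$.

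(a) The first claim is (3) with $x'=y$ and $x$ slightly larger than $y$.

For the second, let $j\in[0,t'+1]$ be an integer. By (G4), $S_{W/3,j}(0)<S_{2W/3,j}(0)<t_*$. So (3), with observation time $j$, gives a spine key in $[W/3,2W/3)$ at time $j$. By (T3) and the speed bound, the spine contains a key in $(w,W)$ at every time in $[0,t']$. By (G2), this key is not the minimum. Hence the minimum and its right subtree lie below $W$ throughout $[0,t']$.

Now trace a spine key $y$ back through the deleted spine keys that it succeeded. By (2) and (T3), we arrive at a key $z\le W$ with $\pi(z)=y$. Apply (1).

(b) By (2), no node present at time $t_*$ survives. If the node holding $y$ was created with $z$, then (1) and (G4) give
$$s\le\beta(z)\le y-z+w^4\sqrt{y-z+1}.$$
Since $s\ge W$, this forces $y-z>s/2$. Apply (1) again.

(c) The first claim follows from (3) and (G4).

For rule H, consider $[x',x)$ with $x-x'=W\sqrt s$. Let $z$ be the first key that takes $S_x$ to a time at least $s$. If there is none, let $z$ be the last key used by $S_x$. Then $S_x(z-)=\beta(z)\le s+w$, and (G4) gives $x-z+1\le4sw^8$. If $z\ge x'$, then $S_{x'}(z-)=0$. If $z<x'$, then (G4) gives
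$$S_x(z-)-S_{x'}(z-)\ge W\sqrt s-4w^8\sqrt s>0.$$
In either case $\pi(z)\in[x',x)$ by Lemma 2. If $\beta(z)\ge s$, its node has age at least $s$ by (T2). Otherwise $z$ was the last key used, so $\pi(z)$ is on the spine.

For rule K we may assume $s\le\sqrt N$. At time $\lceil s\rceil$, choose a key within $w$ of the midpoint of the interval. By (T2), we can track it and its neighbours to time $0$ without ever passing to a younger node. By the speed bound we stay inside the interval, and both neighbours always exist. ∎

## 4. How long two sweeps stay apart

Let $\nu(dJ)=e^{-(\beta-\alpha)}\,d\alpha\,d\beta$, a measure on intervals $J=(\alpha,\beta)$. The keys have intensity $dz\,\nu(dJ)$. If they formed a Poisson process, sweeps would be Markov in the level. They do not, because each deletion is tied to an insertion. We first show that this dependence has little effect.

Given $J$, let $\mathcal K^0$ be $\mathcal K$ without the keys of slot 1 whose lifetimes meet $J$. The removed lifetimes span an interval $(\alpha',\beta')\supset J$. Form $\mathcal K^J$ by adding to $\mathcal K^0$ two keys with lifetimes $(\alpha',\alpha)$ and $(\beta,\beta')$ and fresh uniform values. The Mecke formula [12, Chapter 4], applied to consecutive Poisson points in each slot, gives
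$$\mathbb E\sum_{z\in\mathcal K}\chi\big(z,J(z),\mathcal K\setminus\{z\}\big)=\int_0^N\!\!\int\mathbb E\,\chi(z,J,\mathcal K^J)\,\nu(dJ)\,dz\tag{4}$$
for nonnegative or integrable $\chi$. Note that $\mathcal K^J$ does not depend on $z$.

Let $f_J$ act on vectors coordinatewise, and put
$$\mathcal Ag(u,\mathbf s)=-\partial_ug(u,\mathbf s)+\int\big[g(u,f_J\mathbf s)-g(u,\mathbf s)\big]\,\nu(dJ).$$

**Lemma 4.** Let $\mathbf S$ be a vector of at most four sweeps from deterministic points $(x_i,t_i)$ with $0\le t_i\le w$. Let $0\le a\le b\le\min_ix_i$. Let $g(u,\mathbf s)$ be Lipschitz in $u\in[a,b]$, with $|g|,|\partial_ug|\le N$. Suppose that $|g(u,f_J\mathbf s)-g(u,\mathbf s)|\le M$ whenever $|J|\le w$. Then, up to a negligible term,
$$\mathbb Eg(a,\mathbf S(a))-\mathbb Eg(b,\mathbf S(b))=\mathbb E\int_a^b\mathcal Ag(u,\mathbf S(u))\,du+\tilde O(M\Lambda/N),$$
where $\Lambda$ may be chosen as follows.

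(i) One may always take $\Lambda=N$.

(ii) Suppose there are two sweeps, both starting at level $b$, and $g$ vanishes when its two time coordinates agree. Then one may take $\Lambda$ to be the expected length of the set of levels in $(a,b)$ at which the sweeps differ.

*Proof.* We may assume $M\le2N$. Pathwise, the change in $g$ is $-\int_a^b\partial_ug\,du$ plus the jumps caused by keys in $(a,b)$.

Let $\mathcal D$ be the set of intervals of length at most $w$ that meet $[0,2N]$. Then $\nu(\mathcal D)\le2N+1$. On $\mathcal G$ the sweeps stay in $[0,2N]$, and only keys with lifetimes in $\mathcal D$ cause jumps. The intervals longer than $w$ that contain a given time have $\nu$-mass $(1+w)e^{-w}$. So we may restrict both the sum of jumps and the integral in $\mathcal A$ to $\mathcal D$, at negligible cost.

By (4), it remains to bound
$$\int_{\mathcal D}\big|\mathbb E\Psi_J(\mathcal K^J)-\mathbb E\Psi_J(\mathcal K)\big|\,\nu(dJ),\qquad \Psi_J=\int_a^b\big[g(u,f_J\mathbf S(u))-g(u,\mathbf S(u))\big]\,du.$$

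Fix $J\in\mathcal D$ and put $J^*=(\alpha-w,\beta+w)$. Both $\mathcal K$ and $\mathcal K^J$ consist of $\mathcal K^0$ and some *extra keys*. Let $A_J$ be the event that (G2) holds, that there are at most $3w$ extra keys in total, and that their lifetimes lie in $J^*$. Its complement has negligible probability. The event is determined by $\mathcal K^0$ and the lifetimes. Given these, the values of the extra keys are independent and uniform.

In case (i), let $U_J$ be the set of levels at which some sweep has started and lies in $J^*$. In case (ii), keep only those such levels in $(a,b)$ at which the two sweeps differ. By (G2), a sweep stays in any time interval $[j,j+1)$ over a range of at most $w$ levels. So on $A_J$, in each of the three configurations,
$$|U_J|\le16w^2,\qquad|\Psi_J|\le16Mw^2.$$

Suppose no extra key has its value in $U_J(\mathcal K^0)$. In case (i), the sweeps are then identical in the three configurations. In case (ii), they are identical until they merge or reach level $a$. In both cases $U_J$ and $\Psi_J$ are identical. On $A_J$, the conditional probability that some extra key does have its value in $U_J(\mathcal K^0)$ is at most
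$$3w\,|U_J(\mathcal K^0)|/N\le48w^3/N\le1/2.\tag{5}$$
It follows that $\mathbb E[|U_J(\mathcal K^0)|;A_J]\le2\,\mathbb E|U_J(\mathcal K)|$. Hence, up to a negligible term,
$$\big|\mathbb E\Psi_J(\mathcal K^J)-\mathbb E\Psi_J(\mathcal K)\big|\le\frac{192Mw^3}{N}\,\mathbb E|U_J(\mathcal K)|.$$
Finally, $\nu\{J:s\in J^*\}=2w+1$ for every time $s$. Fubini's theorem gives $\int\mathbb E|U_J(\mathcal K)|\,\nu(dJ)\le4(2w+1)\Lambda$. ∎

Let $\xi$ be a standard exponential independent of $\mathcal K$. For $0\le m\le N$, define
$$q(m)=\mathbb P\big(S_{N,0}(N-m)<S_{N,\xi}(N-m)\big),\qquad Q(m)=\int_0^mq(r)\,dr.$$
The function $q$ is nonincreasing.

**Lemma 5.** Let $I\subset(0,N)$ be an interval, and let $m(y)\in[0,y]$ be measurable. The expected number of keys $y\in I$ that are alive at $0$ and reach level $y-m(y)$ is
$$\int_Iq(m(y))\,dy+\tilde O(1).$$

*Proof.* Apply (4). The restriction of $\nu$ to $\{J\ni0\}$ is a probability measure under which $\beta$ is standard exponential. For $|J|\le w$, (5) shows that the sweeps from $(y,0)$ and $(y,\beta)$ are the same in $\mathcal K^J$ as in $\mathcal K$, except with probability $\tilde O(1/N)$. Now shift the window of values from $(y-m(y),y)$ to $(N-m(y),N)$. ∎

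Next we compute $\mathcal A$ on functions of the lag $\delta=s_2-s_1\ge0$. The intervals containing $s_1$ have $\nu$-mass $1$. Those containing $s_2$ but not $s_1$ have mass $1-e^{-\delta}$. In both cases the overshoot is standard exponential. So $\mathcal A$ acts on $\varphi(s_2-s_1)$ as
$$\mathcal L\varphi(\delta)=\mathbb E\big[\varphi((\delta-\xi)^+)-\varphi(\delta)\big]+(1-e^{-\delta})\,\mathbb E\big[\varphi(\delta+\xi)-\varphi(\delta)\big].$$
Since $\mathbb E\min(\xi,\delta)=1-e^{-\delta}$, the jump measure has mean exactly zero. Its second moment is $4-(4+2\delta)e^{-\delta}$, and its third absolute moment is at most $12$. Taylor's theorem gives, for $\varphi\in C^3[0,\infty)$,
$$|\mathcal L\varphi(\delta)-2\varphi''(\delta)|\le C\big(|\varphi''(\delta)|e^{-\delta/2}+\|\varphi'''\|_\infty\big).\tag{6}$$

We use the test functions
$$\Phi(s,\delta)=\int_0^\delta\frac{e^{-r^2/(8s)}}{\sqrt{2\pi s}}\,dr,\qquad F(s,\delta)=\int_0^s\Phi(r,\delta)\,dr.$$
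Both vanish at $\delta=0$. With primes denoting derivatives in $\delta$, we have $\partial_s\Phi=2\Phi''$, and hence
$$2F''=\Phi-1,\qquad|F'''|\le s^{-1/2},\qquad0\le F'\le F'(s,0)=\sqrt{2s/\pi}.\tag{7}$$

**Proposition 6.** Uniformly for $0\le m\le N$,
$$Q(m)=\sqrt{2m/\pi}+\tilde O(1).$$
Consequently $q(m)\le Q(m)/m=\tilde O(m^{-1/2})$ for $m\ge1$.

*Proof.* Let $\Delta(u)=S_{N,\xi}(u)-S_{N,0}(u)$, $a=N-m$ and $b=N$. We apply Lemma 4(ii) conditionally on $\xi$, discarding the negligible event $\xi>w$. The average of $\Lambda$ over $\xi$ is at most $Q(m)$.

First take $\varphi(\delta)=\mathbf 1_{\{\delta>0\}}(2-e^{-\delta/2})$, with $M=2$. Direct integration gives
$$\mathcal L\varphi(\delta)=-\tfrac23e^{-\delta/2}-\tfrac13e^{-3\delta/2}\qquad(\delta>0),$$
and $\mathcal L\varphi(0)=0$. Therefore
$$\mathbb E\int_a^b\mathbf 1_{\{\Delta(u)>0\}}e^{-\Delta(u)/2}\,du=\tilde O(1).\tag{8}$$

Next take $g(u,\mathbf s)=F(u-a,s_2-s_1)$, with $M=w\sqrt m$. By (6) and (7),
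$$\mathcal Ag=\mathbf 1_{\{\delta>0\}}\Big(-1+O\big(e^{-\delta/2}+(u-a)^{-1/2}\big)\Big).$$
Also $g(a,\cdot)=0$ and $\mathbb EF(m,\xi)=\sqrt{2m/\pi}+O(1)$. Since $q$ is nonincreasing, Chebyshev's integral inequality gives
$$\int_0^mq(r)(m-r)^{-1/2}\,dr\le2Q(m)/\sqrt m.$$
Lemma 4 and (8) now yield
$$\big|Q(m)-\sqrt{2m/\pi}\big|\le\tilde O(1)+\big(Cm^{-1/2}+\tilde O(N^{-1/2})\big)\,Q(m).$$
For $m$ above a constant, the coefficient of $Q(m)$ is at most $1/2$, so $Q(m)\le2\sqrt m+\tilde O(1)$. Substituting this back proves the claim. For bounded $m$ the claim is trivial. ∎

## 5. Proof of Theorem 1

Depths are at most $N$, so the complement of $\mathcal G$ contributes negligibly to all expectations.

By Lemmas 3(a) and 5 and Proposition 6, the expected number of spine keys that do not reach level $0$ is at most
$$W+Q(N-W)-\big(Q(N)-Q(W)\big)+\tilde O(1)=\tilde O(1).$$
Let $B(x)$ be the number of spine keys below $x$. It follows that, uniformly in $x\in[0,N]$,
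$$\mathbb EB(x)=Q(x)+\tilde O(1)=\sqrt{2x/\pi}+\tilde O(1).\tag{9}$$

The total depth $ND$ is the sum over all nodes of their numbers of proper descendants.

**Spine nodes.** The proper descendants of a spine key are the smaller keys together with its right subtree. These right subtrees are disjoint, so they contribute at most $N$ in total. By (G3), there are $y+\tilde O(\sqrt N)$ keys below $y$. So, by (9), the expected contribution of the spine is
$$\int_0^N\mathbb E\big[B(N)-B(x)\big]\,dx+\tilde O(N)=\frac13\sqrt{\frac2\pi}\,N^{3/2}+\tilde O(N).$$

**Other nodes.** Let $s\ge1$, and take a node off the spine with age less than $2s$. Its subtree holds consecutive keys, none of which is a $2s$-barrier. By Lemma 3(c) and (G3), it has $O(h(2s))$ descendants.

For $W\le s\le2N$, the expected number of nodes of age at least $s$ is at most
$$Nq(s/2)+\tilde O(1)=\tilde O(N/\sqrt s),$$
by Lemmas 3(b) and 5. For $1\le s<W$, the bound $\tilde O(N/\sqrt s)$ is trivial.

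Group the ages into $[0,1)$ and the intervals $[s,2s)$ with $s=2^i\le2N$. The nodes off the spine then contribute at most
$$\tilde O(N)+\sum_s\tilde O\big(Nh(2s)/\sqrt s\big)$$
in expectation. This is $\tilde O(N)$ under rule H and $\tilde O(N^{5/4})$ under rule K. Divide by $N$. ∎

## 6. Proof of Theorem 2

The spine ancestors of a key $y$ are the spine keys above $y$ and at most one other. So it suffices to show that $B$ is concentrated, and that every key has $o(\sqrt N)$ ancestors off the spine.

### Step 1: concentration of the spine

Fix $0<\eta<\theta\le1$, and put $\ell=N^{0.45}$ and $\kappa=N^{0.9}$. For the points $y_i=i\ell$ in $[\eta N,\theta N-\ell]$, define
$$Y_i(u)=\Phi\big(\kappa+u,\ S_{y_i+\ell}(u)-S_{y_i}(u)\big),\qquad0\le u\le y_i.$$
We have $0\le Y_i\le1$, and $Y_i(0)=0$ if the two sweeps merge. So (3) gives $\sum_iY_i(0)\le B(\theta N)$ on $\mathcal G$. By (G4), uniformly on $\mathcal G$,
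$$Y_i(y_i)=(1+o(1))\,p_i,\qquad p_i=\frac{\ell}{\sqrt{2\pi y_i}}\asymp N^{-0.05}.$$

For $s\ge\kappa$ we have $|\Phi'''|\le C\kappa^{-3/2}$ and $|\Phi''|\le C\delta\kappa^{-3/2}$. Let $g_i$ be the function defining $Y_i$. By (6), $|\mathcal Ag_i|\le C\kappa^{-3/2}$. Apply Lemma 4(i) with $M=w\kappa^{-1/2}$. Uniformly in $u\le y_i$,
$$\mathbb EY_i(u)=\mathbb EY_i(y_i)+O(N^{-0.35})=(1+o(1))\,p_i.$$

Now let $y_i-y_j\ge N^{0.6}$. On $\mathcal G$, at every level below $y_j$, the times of pair $i$ exceed those of pair $j$ by more than $w$. No interval of length at most $w$ can then move both pairs. So along these sweeps,
$$\mathcal A(g_ig_j)=g_i\,\mathcal Ag_j+g_j\,\mathcal Ag_i$$
up to a negligible term. Lemma 4(i) for four sweeps gives
$$\mathbb E[Y_i(0)Y_j(0)]=\mathbb E[Y_i(y_j)Y_j(y_j)]+O(N^{-0.35})=(1+o(1))\,p_ip_j.$$

Only $O(N^{0.7})$ pairs $(i,j)$ have $|y_i-y_j|<N^{0.6}$. Hence $\sum_iY_i(0)$ has variance $o(N)$, and its mean is asymptotic to $\sqrt{2N/\pi}\,(\sqrt\theta-\sqrt\eta)$.

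Since $\eta$ is arbitrary, the negative part of $B(\theta N)/\sqrt N-\sqrt{2\theta/\pi}$ tends to $0$ in probability. It is bounded, so it also tends to $0$ in mean. By (9), so does the positive part. As $B$ is monotone,
$$N^{-1/2}\sup_{x\le N}\big|B(x)-\sqrt{2x/\pi}\big|\longrightarrow0\quad\text{in probability.}\tag{10}$$

### Step 2: ancestors off the spine

Choose $m\sim N^{1/8}$ with $N/m$ an integer. Call a key $y>m$ *long* if it is alive at $0$ and reaches level $y-m$.

Work on $\mathcal G$ and consider the ancestors off the spine of any given key. By Lemma 3(c), they lie within distance $W\sqrt N$ of that key. Those of age less than $2m$ lie within distance $h(2m)$, so there are $\tilde O(m)$ of them. The others are long, by Lemma 3(b).

Cut $(0,N)$ into blocks of length $m$, and let $I$ be a union of $\lceil3W\sqrt N/m\rceil$ consecutive blocks. By a union bound, it suffices to show that $I$ contains $\tilde O(N^{7/16})$ long keys, outside a negligible event.

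Let $I'$ be $I$ together with the block below it, if there is one. Call a key *relevant* if its value is in $I'$ and its lifetime meets $[0,2m]$. On $\mathcal G$, whether a key in $I$ is long depends only on the relevant keys in its own block and the block below. The expected number of relevant keys in a slot is
$$p=(2m+1)|I'|/N=\tilde O(N^{-3/8}).$$
The probability that some slot has more than $w$ relevant keys is negligible.

Keep only the first $w$ relevant keys of each slot. Using only the kept keys, count the long keys in each block of $I$. Cap each count at $2m$, and let $Z$ be the sum of the capped counts. By (G3), $Z$ equals the true count outside a negligible event. So Lemma 5 and Proposition 6 give
$$\mathbb EZ\le|I|\,q(m)+\tilde O(1)=\tilde O(N^{7/16}).$$

Each kept key affects at most two blocks. Removing the keys of one slot therefore changes $Z$ by at most $c=4wm$, and does not change it if the slot has no relevant key. Reveal the independent slots one at a time. The Doob martingale of $Z$ has increments bounded by $2c$, and its conditional variances sum to at most $V=Npc^2$. For such a martingale, Freedman's inequality [7] states that
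$$\mathbb P(Z-\mathbb EZ\ge\lambda)\le\exp\Big(-\frac{\lambda^2}{2(V+2c\lambda)}\Big).$$
This is negligible for $\lambda=w\sqrt V=\tilde O(N^{7/16})$. Together with (10), this proves the theorem. ∎

## 7. The steady state and the proof of Theorem 3

**Existence and uniqueness.** Consider the following sequence of $2N$ updates. The first $N$ replace all keys by keys above $N/2$. The next $N$ delete those keys in decreasing order and insert keys below $N/2$. This has a positive probability that does not depend on the initial tree. Under either rule, the result is the tree built by inserting the last $N$ keys into an empty tree. So Doeblin's condition holds, and the chain converges to a unique stationary law.

**Upper bound.** Under rule H, on $\mathcal G$, facts (T1) and (T2) together with (2) show that the node holding $y$ has age
$$\max\{\beta(z):\pi(z)=y\}.$$
The keys and ages determine the tree, because the root of each subtree is its oldest node. So for $n\ge(1+\varepsilon)N^2$, the final tree on $\mathcal G$ depends only on $\mathcal K$. This couples the chains from any two initial trees with negligible failure probability.

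**Lower bound.** Let $n=\lfloor(1-\varepsilon)N^2\rfloor$. Take as initial keys those of $\mathcal K$ present just before the last $n$ updates. Their values are independent of the slots and values used by these updates. Arrange them in a path with the smallest key $z$ at the root.

With probability tending to one, $\mathcal G$ holds, $z\le w$, and $\beta(z)\le(1-3\varepsilon/4)N$. Put $x=(1-\varepsilon/2)N$. Then (G4) gives $S_x(z-)\ge\beta(z)$, so $\pi(z)<x$ by Lemma 2. Under rule H, the root node is destroyed only when its key is deleted and has no successor. The final root therefore holds $\pi(z)<(1-\varepsilon/2)N$.

In the steady state, the root holds the largest spine key. By Lemma 3(c), this key is at least $N-W\sqrt N$ with probability tending to one. So the total variation distance tends to $1$ for our random initial tree. By convexity, the same holds for the worst initial tree. ∎
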